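\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\newtheorem{question}{Question}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cA}{\mathcal A}
\newcommand{\dv}{\operatorname{div}}

\title{\textbf{Double exponential conservation of adiabatic invariants:\\ magnetic traps and triple systems}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study real-analytic Hamiltonian systems in which each degree of freedom is slower than the previous one by a factor $\eps$. Under a generic condition, we prove that all the adiabatic invariants stay within $O(\eps)$ of their initial values for a time $\exp(\exp(c/\eps))$. No resonance is removed and no arithmetic condition is imposed. As a consequence, a generic magnetic trap without symmetry, and also any field close to a dipole, confines all its regularly trapped particles for a time which is doubly exponential in the inverse Larmor radius. In the planar three-body problem with arbitrary masses, the same method shows that the semi-major axes and eccentricities of a hierarchical triple are stable for a time which is doubly exponential in the ratio of the periods. In both problems, earlier bounds valid for all such initial conditions contained a single exponential.
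\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the time during which a Hamiltonian system with widely separated time scales keeps its adiabatic invariants. The guiding example is a charged particle in a magnetic trap without any symmetry. We will show that, for a generic real-analytic field, the confinement time is at least a double exponential of the inverse Larmor radius. This will follow from a statement about any number of degrees of freedom, and the method will also apply to the planar three-body problem. We first describe these problems and what is known about them.

\subsection{Magnetic traps}

Let $B$ be a real-analytic, divergence-free and nowhere vanishing vector field on an open subset of $\R^3$. In suitable units, a charged particle obeys
\begin{equation}\label{lorentz}
\ddot x=\eps^{-1}\,\dot x\times B(x),\qquad |\dot x|=1,
\end{equation}
where $\eps$ measures its Larmor radius. A trapped particle gyrates around a field line with a period of order $\eps$, bounces between two mirror points with a period of order $1$, and drifts across the field lines with a period of order $\eps^{-1}$. Each motion has an adiabatic invariant (\cite{NT60}). The first one is the magnetic moment
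\[ \mu(x,\dot x)=\frac{|\dot x\times B(x)|^2}{2|B(x)|^3}. \]
For $\mu>0$, a \emph{$\mu$-arc} is a compact arc of a field line on which $2\mu|B|<1$, except at the two endpoints, where $2\mu|B|=1$ and the derivative of $|B|$ along the line is non-zero. The $\mu$-arcs form a real-analytic surface. The second invariant is the function on this surface given by
\[ \cJ=\frac1\pi\int\sqrt{1-2\mu|B|}\;dl . \]

\begin{definition}
A drift shell $S(\mu,J)\subset\R^3$ is the union of the $\mu$-arcs that belong to a closed curve on which $\cJ=J$ and $d\cJ\neq0$. A trap is a field $B$ together with a continuous family of drift shells $S(\mu,J)$, where $(\mu,J)$ runs over a closed disc $\Delta\subset(0,\infty)^2$.
\end{definition}

A drift shell is an annulus, and it persists under small changes of $(\mu,J)$ and of $B$. The third invariant is the \emph{flux function} $F(\mu,J)$. By definition, $2\pi F$ is the flux of $B$ through the surface swept by one boundary circle of the shell as the parameters move from a reference point to $(\mu,J)$. It is defined up to a sign and an additive constant.

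We say that a particle is \emph{launched on} $S(\mu,J)$ if $x(0)\in S(\mu,J)$ and $\mu(x(0),\dot x(0))=\mu$. As $(\mu,J)$ varies in $\Delta$, these initial conditions fill a region of the energy surface which has non-empty interior and does not depend on $\eps$.

\begin{problem}\label{pb}
In a trap without symmetry, how long does a particle launched on a drift shell remain close to it?
\end{problem}

\subsection{Perpetual confinement and Arnold diffusion}

If $B$ is axisymmetric, there are only two degrees of freedom after reduction. Arnold \cite{Arn63} proved that, under a twist condition, the particle is then confined forever, because invariant tori separate each energy surface. The dipole was treated by Braun \cite{Bra70}. Even in that case the adiabatic series are not expected to converge (\cite{DF76}).

Without symmetry, invariant tori no longer separate the energy surface, and KAM theory says nothing about the particles that lie between them. These are expected to escape by Arnold diffusion. Chirikov's work on resonances \cite{Chi60,Chi79} was largely motivated by particle losses in traps. In his heuristic theory, the diffusion rate is exponentially small in a power of the size of the resonant terms. Since these terms are themselves exponentially small in $\eps$, one is led to expect a doubly exponential lifetime. To our knowledge, no bound of this type has been proved.

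\subsection{Effective confinement}

The three invariants can be corrected to all orders in $\eps$ (Gardner \cite{Gar59}, Kruskal \cite{Kru62}). For analytic systems, Neishtadt \cite{Nei84} showed that a single fast phase can be eliminated up to an exponentially small remainder. Exponentially long trapping in a non-uniform field was established by Benettin and Sempio \cite{BS94}; see also \cite{AKN06}. A single exponential is the limit of averaging alone, as Remark~\ref{remlin} will show.

Double exponentials are known in another part of perturbation theory. Morbidelli and Giorgilli \cite{MG95} found them near a Diophantine torus with convex torsion, by applying Nekhoroshev's theorem \cite{Nek77} to a Birkhoff normal form whose remainder is already exponentially small. Bounemoura, Fayad and Niederman \cite{BFN20} made this argument generic near an elliptic equilibrium, and in \cite{BFN17} near a torus. Their key idea is that the steepness of a normal form which changes with the scale can be secured once and for all, by a condition on a finite jet. This condition survives the higher order corrections, and it fails only on a semi-algebraic set of positive codimension.

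We take this idea from \cite{BFN20}. The double exponentials of those papers concern shrinking neighborhoods of one invariant object with a Diophantine frequency. Here the separation of the time scales will replace the Diophantine condition, and it does so at all points of a fixed region simultaneously.

\subsection{Hierarchical triple systems}

In the planetary problem, semi-major axes are stable for exponentially long times (\cite{Nek77,Nie96}). The long-time stability of the eccentricities is recalled as an open problem by Pinzari \cite{Pin13}. She proved exponential stability of all the actions in the planar three-body problem, for small planetary masses and small eccentricities, after removing the mean-motion resonances.

We will consider the \emph{lunar} regime, in which the masses are arbitrary and one body revolves far from the other two. There, invariant tori were constructed by F\'ejoz \cite{Fej02}, and averaging gives a stability time which is exponential in the ratio of the periods. With four bodies in space, hierarchical systems can be unstable on much shorter time scales (\cite{CFG24}).

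\subsection{Main results}

We will use the following conventions.
\begin{itemize}
\item A constant or a set is \emph{fixed} if it does not depend on $\eps$, which is always assumed small. The constants $c,C$ and those implied by $O(\cdot)$ are fixed.
\item A function is real-analytic on a complex set if it is holomorphic there and real at real points. Two fields are \emph{close} if they are uniformly close on a given complex neighborhood of the union of the shells.
\item We set $\T=\R/2\pi\mathbb Z$, and we write $P_2(k,m)$ for the space of real polynomials in $k$ variables whose monomials have degrees between $2$ and $m$.
\end{itemize}

Our answer to Problem~\ref{pb} is the following.

\begin{Main}\label{thA}
There is an open and dense set of traps, which contains the dipole $B=-\nabla(x_3/|x|^3)$ over any disc $\Delta$, with the following property. For each trap in this set there exist $\eps_0,c,C>0$ such that, if $\eps\leq\eps_0$ and $(\mu,J)\in\Delta$, every solution of~\eqref{lorentz} launched on $S(\mu,J)$ satisfies
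\[ \operatorname{dist}\big(x(t),S(\mu,J)\big)+|\mu(x(t),\dot x(t))-\mu|\leq C\eps,\qquad |t|\leq\exp\big(\exp(c/\eps)\big). \]
\end{Main}

In particular the theorem applies to every field close to a dipole, with a closeness that does not depend on $\eps$.

Theorem~\ref{thA} will come from a statement about $d$ degrees of freedom $z_j=(p_j,q_j)$, where $p_j\in\R$ and $q_j$ belongs to $\R$ or to $\T$, governed by
\begin{equation}\label{slowfast}
\dot q_j=\eps^{j-1}\partial_{p_j}H_\eps,\qquad \dot p_j=-\eps^{j-1}\partial_{q_j}H_\eps,\qquad 1\leq j\leq d .
\end{equation}
Adiabatic theory introduces action-angle variables for $z_1$ with the slower variables frozen, then for $z_2$, and so on. To formalize this, write $w_j=(I_1,\dots,I_j,z_{j+1},\dots,z_d)$, so that $w_0=z$ and $w_d=I$.

\begin{definition}\label{defit}
A real-analytic function $H_0(z)$ is iteratively integrable over a compact set $D\subset\R^d$ if there exist compact sets $C_j$ of points $w_j$, with $C_d=D$, real-analytic functions $K_j$ near $C_j$, with $K_0=H_0$, and real-analytic diffeomorphisms $\psi_j:(\theta_j,w_j)\mapsto w_{j-1}$ from a neighborhood of $\T\times C_j$ onto a neighborhood of $C_{j-1}=\psi_j(\T\times C_j)$, such that for $1\leq j\leq d$:
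\begin{itemize}
\item[(i)] $\psi_j$ replaces $(I_j,\theta_j)$ by $z_j$ and leaves the other variables unchanged; when those are frozen, $dp_j\wedge dq_j=dI_j\wedge d\theta_j$ and $\oint p_j\,dq_j=2\pi I_j$;
\item[(ii)] $K_{j-1}\circ\psi_j=K_j$ and $\partial_{I_j}K_j\neq0$.
\end{itemize}
\end{definition}

The composition of the $\psi_j$ identifies $C_0$ with $\T^d\times D$, and defines near $C_0$ the \emph{adiabatic invariants} $I(z)$. We have $H_0(z)=K(I(z))$ with $K:=K_d$. Our non-degeneracy condition goes back to Ilyashenko \cite{Ily86}.

\begin{definition}\label{defft}
A real-analytic function $K$ is of finite type at $I\in\R^d$ if $\nabla K(I)\neq0$ and if, for every non-zero linear subspace $\Lambda\subset\nabla K(I)^\perp$, the function $u\mapsto K(I+u)$ has an isolated critical point at the origin of the complexification $\Lambda_\C$. A trap is non-degenerate if $I_3-F(I_1,I_2)$ is of finite type at all points of the graph of $F$ over $\Delta$.
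\end{definition}

The first ingredient is that finite type implies double exponential stability.

\begin{Main}\label{thB}
Let $d\geq3$, let $H_0$ be iteratively integrable over $D$, and assume that $K$ is of finite type on $D$. Let $H_\eps$ be real-analytic, with $H_\eps-H_0=O(\eps)$, on a fixed complex neighborhood of $C_0$. Then there exist $\eps_0,c,C>0$ such that, for $\eps\leq\eps_0$, every solution of~\eqref{slowfast} starting in a certain fixed neighborhood of $C_0$ is defined and satisfies
\[ |I(z(t))-I(z(0))|\leq C\eps\qquad\text{for }|t|\leq\exp\big(\exp(c/\eps)\big). \]
\end{Main}

The second ingredient is that finite type is generic, and remains so within the much smaller class of magnetic systems.

\begin{Main}\label{thC}
\begin{itemize}
\item[(i)] There is $m=m(d)$ such that, if $H_0$ is iteratively integrable over $D$, then $H_0(z)+P(I(z))$ satisfies the hypotheses of Theorem~\ref{thB} for an open set of full Lebesgue measure of small polynomials $P\in P_2(d,m)$.
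\item[(ii)] Every trap close enough to a non-degenerate trap is non-degenerate. Every trap $B$ belongs to a finite-dimensional analytic family of traps $B_\tau$, with $B_0=B$, such that $B_\tau$ is non-degenerate for almost every small $\tau$.
\item[(iii)] The dipole is non-degenerate over every disc $\Delta\subset(0,\infty)^2$.
\end{itemize}
\end{Main}

\begin{proof}[Proof of Theorem~\ref{thA}]
Take the set of non-degenerate traps. By Theorem~\ref{thC} it is open and dense and contains the dipole. The estimate is Proposition~\ref{proptrap}, which deduces it from Theorem~\ref{thB}.
\end{proof}

The three-body problem does not have the form~\eqref{slowfast}, and its steepness degenerates as the bodies separate. The method still applies, and no generic condition is needed. We denote by $a_1,e_1$ and $a_2,e_2$ the semi-major axes and eccentricities of the inner and outer osculating ellipses in Jacobi coordinates.

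\begin{Main}\label{thD}
Fix three positive masses and $0<e_-<e_+<1$. There exist $\varrho_0,c,C>0$ with the following property. Every solution of the planar three-body problem with $e_1(0),e_2(0)\in[e_-,e_+]$ and $\varrho:=a_1(0)/a_2(0)\leq\varrho_0$ is free of collisions and satisfies
\[ \Big|\frac{a_j(t)}{a_j(0)}-1\Big|+|e_j(t)-e_j(0)|\leq C\varrho,\qquad j=1,2, \]
for $|t|\leq a_1(0)^{3/2}\exp\big(\exp(c\varrho^{-3/2})\big)$.
\end{Main}

Here $\varrho^{-3/2}$ is proportional to the ratio of the two periods. The two ellipses may be described in the same direction or in opposite directions, and all mean-motion resonances are included.

\begin{remark}\label{remlin}{\rm
Some condition on $K$ is necessary in Theorem~\ref{thB}. Take $z_j=(I_j,\theta_j)$, $\eps=1/N$ and $H_\eps=I_1+I_2+I_3+e^{-2N}\sin(\theta_1-N\theta_2)$. The last term is $O(\eps)$ for $|\operatorname{Im}\theta_j|\leq1$. The angle $\theta_1-N\theta_2$ is constant along solutions, so $I_1$ can move by $1$ in time $e^{2/\eps}$.}
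\end{remark}

\begin{remark}\label{remopt}{\rm
Up to the power of $\eps$, the double exponential in Theorem~\ref{thB} cannot be improved. For $\eps=1/N$, the covering $(\theta_1,\theta_2,\theta_3)\mapsto(\theta_1,N\theta_2,N^2\theta_3)$ sends the solutions of~\eqref{slowfast} for
\[ H_\eps=K(I)+\nu f(\theta_1,N\theta_2,N^2\theta_3) \]
onto those of the standard nearly integrable system $K+\nu f$. If $f$ is a bounded trigonometric polynomial of fixed degree, one may take $\nu=e^{-CN^2}$. In Arnold's example, Bessi \cite{Bes96} obtained a drift of order one in time $\exp(C\nu^{-1/2})$. There $K$ is quasi-convex, hence of finite type, and a unimodular change of angles makes the three frequencies non-zero along the drift. This yields a drift of order one in time $\exp(\exp(C\eps^{-2}))$.}
\end{remark}

\subsection{Comments and open questions}

Our results do not cover orbits that meet a separatrix of the bounce or drift motion, along which even a single exponential should not be expected. They also leave out the limiting cases $\mu=0$, $J=0$ and $e_j=0$, where action-angle variables are singular. The techniques of \cite{BFN20} may help with those.

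\begin{question}
Is the time $\exp(\exp(c/\eps))$ optimal, up to the value of $c$, for a generic trap?
\end{question}

\begin{question}
Are non-degenerate traps dense among curl-free traps?
\end{question}

\begin{question}
Does Theorem~\ref{thD} extend to planar hierarchical systems with any number of bodies?
\end{question}

For the second question, note that the deformations we use to prove density do not preserve the condition $\nabla\times B=0$. For the third one, the difficulty is to check steepness.

\section{Steepness and its genericity}

In this section we show that finite type implies a stable form of steepness, we prove part (i) of Theorem~\ref{thC}, and we explain how steepness turns an exponentially small remainder into a doubly exponential time.

\subsection{Stable steepness}

We will have to rescale the actions by different powers of $\eps$. The following version of steepness is convenient for this. We write $\Pi_\Lambda$ for the orthogonal projection onto $\Lambda$.

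\begin{definition}
A function $h$ is $(\kappa,p)$-steep on $U\subset\R^d$ if, for every $I\in U$, we have $|\nabla h(I)|\geq\kappa$ and if, for every non-zero subspace $\Lambda\subset\nabla h(I)^\perp$ and every $0<\xi\leq1$, the set
\[ \{u\in\Lambda \;:\; |u|\leq\kappa,\ |\Pi_\Lambda\nabla h(I+u)|\leq\kappa\xi^p\} \]
can be covered by $p$ balls of radius $\xi$.
\end{definition}

If $L$ is linear and $\|L^{\pm1}\|\leq\lambda$, then $h\circ L^{-1}$ is $(\kappa\lambda^{-p-1},p)$-steep on $L(U)$, directly from the definition. Moreover, $p$ balls of radius $\xi/4p$ cannot meet all the spheres $|u|=\eta$ with $0\leq\eta\leq\xi$. Hence Nekhoroshev's inequality
\begin{equation}\label{maxmin}
\max_{0\leq\eta\leq\xi}\ \min_{u\in\Lambda,\,|u|=\eta}|\Pi_\Lambda\nabla h(I+u)|\geq\kappa'\xi^p,\qquad 0<\xi\leq\kappa',
\end{equation}
holds with $\kappa'=\kappa(4p)^{-p}$.

The next lemma is a uniform version of Ilyashenko's criterion \cite{Ily86}. It plays the role that stably steep polynomials have in \cite{BFN20}.

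\begin{lemma}\label{lemstable}
Let $K$ be of finite type on a compact set $D$ and real-analytic on a complex neighborhood $\mathcal D$ of $D$. There exist $\kappa>0$, $p\geq1$ and a real neighborhood $U$ of $D$ such that every real-analytic $h$ with $|h-K|\leq\kappa$ on $\mathcal D$ is $(\kappa,p)$-steep and of finite type on $U$.
\end{lemma}

\begin{proof}
Let $I_0\in D$ and let $E_0$ be a $d\times l$ matrix whose columns are orthonormal and orthogonal to $\nabla K(I_0)$. The map $G_0(x)=E_0^T\nabla K(I_0+E_0x)$ has an isolated zero at $0\in\C^l$, of some multiplicity $m$. Choose a small ball $\mathcal B$ around $0$ whose closure contains no other zero, and $c>0$ such that $|G_0|\geq4c$ on $\partial\mathcal B$.

Let $G$ be holomorphic near $\overline{\mathcal B}$, with $|G-G_0|\leq c$. We use two standard facts on finite maps (\cite[Chapter 5]{GH78}). For $|y|<2c$, the equation $G(x)=y$ has exactly $m$ solutions $x^1(y),\dots,x^m(y)$ in $\mathcal B$, counted with multiplicity. The coefficients of the polynomials
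\[ W_i(T,y)=\prod_{k=1}^m\big(T-x^k_i(y)\big),\qquad 1\leq i\leq l, \]
are holomorphic in $y$. They are bounded independently of $G$. Since $W_i(x_i,G(x))=0$, Cauchy's estimate gives
\[ |W_i(x_i,0)|\leq C|G(x)| \]
when $x\in\mathcal B$ and $|G(x)|\leq c$. After increasing $C$, this holds on all of $\mathcal B$. So if $|G(x)|\leq\xi^m/C$, each $x_i$ is within $\xi$ of one of the $m$ roots of $W_i(\cdot,0)$. This sublevel set is therefore covered by $m^l$ polydiscs of radius $\xi$, and $G$ has finitely many zeros in $\mathcal B$.

This applies to $G(x)=E^T\nabla h(I+Ex)$ whenever $(I,E,h)$ is close to $(I_0,E_0,K)$. The pairs $(I_0,E_0)$ form a compact set, so finitely many of the neighborhoods just found cover it. If $U$ and $\kappa$ are small enough, they also cover all the pairs $(I,E)$ with $I\in U$ and $E$ an orthonormal frame in $\nabla h(I)^\perp$. The lemma follows.
\end{proof}

\subsection{Genericity of finite type}

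We will use the following classical result (\cite{Tou72}, see also \cite{Wal81}).

\begin{theorem}[Tougeron]\label{tougeron}
Given $l,N\geq1$ and $m$ large enough, there is a real algebraic set $Z_l\subset P_2(l,m)$ of codimension at least $N$ with the following property. If a real-analytic germ at $0\in\R^l$ has no affine part and its Taylor polynomial of degree $m$ is not in $Z_l$, then its complexification has an isolated critical point at $0$.
\end{theorem}

For a function $G$ of $k$ variables, let $T^mG(x)\in P_2(k,m)$ consist of the terms of degrees $2$ to $m$ of its Taylor series at $x$. The next proof follows the dimension count of \cite{Nek73} and \cite[Appendix A]{BFN20}; see also \cite{Bar25}.

\begin{lemma}\label{lemgen}
For each $k$ there is $m=m(k)$ with the following property. Let $G_\tau$, $\tau\in\R^N$, be a real-analytic family of functions near a compact set $D\subset\R^k$. Assume that $\tau\mapsto T^mG_\tau(x)$ is a submersion at $\tau=0$ for every $x\in D$. Then for almost every small $\tau$, every $x\in D$ and every non-zero subspace $V\subset\R^k$, the function
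\begin{equation}\label{secondorder}
u\in V_\C\longmapsto G_\tau(x+u)-G_\tau(x)-dG_\tau(x)u
\end{equation}
has an isolated critical point at $0$.
\end{lemma}

\begin{proof}
Choose $m$ so that the sets $Z_1,\dots,Z_k$ of Theorem~\ref{tougeron} have codimension larger than $k^2+k$. Let $\Sigma$ be the set of $Q\in P_2(k,m)$ such that $Q\circ E\in Z_l$ for some $l$ and some injective linear map $E:\R^l\to\R^k$. For a given $E$ the map $Q\mapsto Q\circ E$ is onto, and $E$ depends on at most $k^2$ parameters. Hence $\Sigma$ is semi-algebraic of codimension larger than $k$.

The map $(x,\tau)\mapsto T^mG_\tau(x)$ is a submersion near $D\times\{0\}$. The preimage of $\Sigma$ is thus a finite union of submanifolds of dimension less than $N$, and its projection to the $\tau$-space has measure zero. Any small $\tau$ outside this projection has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thC}(i)]
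Let $I^j(w_j)$ be the adiabatic invariants expressed in terms of $w_j$, so that
\begin{equation}\label{Ij}
I^0=I,\qquad I^{j-1}\circ\psi_j=I^j,\qquad I^d=\mathrm{Id}.
\end{equation}
For small $P$, the function $H_0+P\circ I$ satisfies Definition~\ref{defit} with the same maps $\psi_j$ and with $K_j+P\circ I^j$ in place of $K_j$. So $K$ is replaced by $K+P$. The map $P\mapsto T^mP(x)$ is a linear isomorphism of $P_2(d,m)$. By Lemma~\ref{lemgen}, $K+P$ is of finite type on $D$ for almost every small $P$, and by Lemma~\ref{lemstable} this is an open condition.
\end{proof}

\subsection{From steepness to double exponential stability}

We need Nekhoroshev's theorem with constants that depend polynomially on the data.

\begin{theorem}[Guzzo--Chierchia--Benettin]\label{gcb}
Given $d\geq3$ and $p\geq1$, there exist $a,A>0$ with the following property. Let $0<\kappa'\leq1/2$ and let $U\subset\R^d$ be open. Let $h(I)$ and $R(\theta,I)$ be real-analytic on the complex $\kappa'$-neighborhood of $\T^d\times U$, with $|h|\leq1/\kappa'$ and $|R|\leq\nu\leq(\kappa')^A$. Assume that $|\nabla h(I)|\geq\kappa'$ and that~\eqref{maxmin} holds for all $I\in U$ and all non-zero $\Lambda\subset\nabla h(I)^\perp$. Then every solution of $h+R$ for which $I(0)$ is at distance larger than $2\nu^a$ from the complement of $U$ satisfies
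\[ |I(t)-I(0)|\leq\nu^a,\qquad |t|\leq\exp(\nu^{-a}). \]
\end{theorem}

This is Theorem~1 of \cite{GCB16}, with all the steepness indices equal to $p$, together with the explicit constants listed after it. Those constants are built from the analyticity widths, the bounds on $\nabla h$ and $\nabla^2h$ and the steepness coefficients by sums, products, powers, maxima and minima. They therefore lie between two powers of $\kappa'$ that depend only on $d$ and $p$. These powers, and the cost of passing to the Fourier norm used there, are absorbed by taking $a<(2dp^{d-1})^{-1}$ and $A$ large.

We call a function \emph{negligible} on a real set if, for some fixed $A$ and $c>0$, it is real-analytic and $O(e^{-c/\eps})$ on the complex $\eps^A$-neighborhood of this set.

\begin{proposition}\label{propdouble}
Let $d\geq3$ and let $A,p,\rho>0$ be fixed. Endow $\T^d\times U$ with the form $\sum_j\lambda_j\,dI_j\wedge d\theta_j$, where $1\leq\lambda_j\leq\eps^{-A}$. Let $h$ be real-analytic and $O(1)$ on a complex neighborhood of $U$ of fixed width, and $(\eps^A,p)$-steep on $U$. Let $R$ be negligible on $\T^d\times U$. Then every solution of $h+R$ for which $I(0)$ is at distance at least $\rho$ from the complement of $U$ satisfies
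\[ |I(t)-I(0)|\leq e^{-c/\eps},\qquad|t|\leq\exp\big(\exp(c/\eps)\big). \]
\end{proposition}

\begin{proof}
The actions $\lambda_jI_j$ are canonical. In these variables, by the two remarks following the definition of steepness, the hypotheses of Theorem~\ref{gcb} hold with $\kappa'$ a fixed power of $\eps$ and with $\nu=Ce^{-c/\eps}$. The condition $\nu\leq(\kappa')^A$ is satisfied for small $\eps$. It remains to decrease $c$.
\end{proof}

\section{Normal forms for separated time scales}

This section contains the proof of Theorem~\ref{thB}.

\subsection{Idea and plan of the proof}

The frequencies of~\eqref{slowfast} have sizes $1,\eps,\dots,\eps^{d-1}$, so there is no resonance of order much smaller than $1/\eps$ anywhere in the region. The angles can then be eliminated one after the other, each at the price of a remainder $e^{-c/\eps}$. This is in substance the normal form behind the classical exponential estimates (\cite{Gar59,Nei84,BS94}). We give a proof because we need to know on which domains its terms are analytic.

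Indeed, the treatment of a slow degree of freedom shifts the faster angles by negative powers of $\eps$. The remainders of the earlier steps then stay analytic only on neighborhoods of width $\eps^A$. This does no harm, because they are exponentially small. The integrable part, which does not depend on those angles, stays analytic and $O(\eps)$-close to $K$ on a fixed neighborhood. This is what Lemma~\ref{lemstable} requires.

\subsection{Averaging over one angle}

Consider variables $\theta\in\T$, $I\in\R$ and $y=(y_1,\dots,y_n)$, where some of the $y_k$ may be angles. We use a Poisson bracket
\[ \{f,g\}=\partial_\theta f\,\partial_Ig-\partial_If\,\partial_\theta g+\{f,g\}_y,\qquad \{f,g\}_y=\sum_{k,l}\pi_{kl}\,\partial_{y_k}f\,\partial_{y_l}g, \]
where the $\pi_{kl}=-\pi_{lk}$ are real constants with $|\pi_{kl}|\leq\gamma$, for some $\gamma\geq1$. Given a bounded real set $Y$ of points $(I,y)$, let $V_\rho$ be the complex $\rho$-neighborhood of $\T\times Y$. We write $[f]$ for the average of $f$ over $\theta$. The following form of Neishtadt's theorem \cite{Nei84} is proved in Appendix~\ref{app}.

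\begin{lemma}\label{lemav}
Let $N(I,y)$ and $f(\theta,I,y)$ be real-analytic on $V_{4\rho}$, with
\[ |\partial_IN|\geq\omega>0,\qquad|\{y_k,N\}|\leq\eta,\qquad|f|\leq\nu,\qquad\gamma\nu\leq\eta . \]
If $\eta$ is small enough, there is a map $\phi:V_\rho\to V_{4\rho}$, which is a composition of time-one maps of real-analytic Hamiltonians $\chi_k$, such that on $V_\rho$
\[ (N+f)\circ\phi=N+[f]+g(I,y)+f_*,\qquad|g|\leq C\eta\nu,\quad|f_*|\leq e^{-c/\eta}\nu,\quad|\phi-\mathrm{Id}|\leq C\eta . \]
Moreover $\sum_k\sup|\nabla\chi_k|\leq C\nu$, the suprema being taken along the flows. The constants and the threshold on $\eta$ depend only on $n$, $\rho$ and $\omega$.
\end{lemma}

We will apply the lemma to functions that do not depend on the angles $\theta'$ already eliminated, treating the conjugate actions as parameters. On the full phase space, the flows of the $\chi_k$ also move $\theta'$. They give \emph{skew maps}, by which we mean real-analytic maps
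\begin{equation}\label{skew}
(\theta',x)\longmapsto(\theta'+u(x),\phi(x)),
\end{equation}
where $\phi$ is bounded and $u=O(\eps^{-A})$ on a fixed complex neighborhood, for some fixed $A$. On a slightly smaller neighborhood, the derivative of such a map is $O(\eps^{-A})$. Hence the composition of a negligible function with a skew map is negligible.

\subsection{Elimination of all the angles}

On the space of points $(\theta_1,\dots,\theta_j,w_j)$, consider the one-form
\[ \Theta_j=\sum_{i\leq j}\eps^{1-i}I_i\,d\theta_i+\sum_{l>j}\eps^{1-l}p_l\,dq_l . \]
The system~\eqref{slowfast} is Hamiltonian with respect to $d\Theta_0$.

\begin{proposition}\label{propnf}
Let $H_\eps$ be as in Theorem~\ref{thB}. For $0\leq j\leq d$, there exist a fixed neighborhood $U_j$ of $C_j$ and a real-analytic embedding $\Phi_j$ of $\T^j\times U_j$ into the phase space, with $\Phi_j^*d\Theta_0=d\Theta_j$, such that:
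\begin{itemize}
\item[(a)] $H_\eps\circ\Phi_j=N_j(w_j)+R_j$, where $R_j$ is negligible on $\T^j\times U_j$, and where $N_j$ is real-analytic with $N_j-K_j=O(\eps)$ on a fixed complex neighborhood of $C_j$;
\item[(b)] $I\circ\Phi_j=I^j(w_j)+O(\eps)$ on $\T^j\times U_j$;
\item[(c)] for every fixed neighborhood $U'\subset U_j$ of $C_j$, the set $\Phi_j(\T^j\times U')$ contains a fixed neighborhood of $C_0$ when $\eps$ is small.
\end{itemize}
\end{proposition}

\begin{proof}
For $j=0$, take the identity. Assume the statement for $j-1$, and write $\theta'=(\theta_1,\dots,\theta_{j-1})$ and $x=(\theta_j,w_j)$. We make three changes of variables, shrinking the fixed neighborhoods each time.

\medskip\noindent\emph{Step 1: action-angle variables.} Let $\sigma=\psi_j^*(p_j\,dq_j)-I_j\,d\theta_j$. By Definition~\ref{defit}(i), its coefficient along $d\theta_j$ has zero average, so it equals $\partial_{\theta_j}S$ for some real-analytic $S(x)$. Therefore
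\[ \sigma=dS+\sum_{i\leq j}\sigma_i(x)\,dI_i+\sigma', \]
where $\sigma'$ is a combination of the $dp_l$ and $dq_l$ with $l>j$. Since $d\sigma$ has no term in $dI_j\wedge d\theta_j$, the function $\sigma_j$ does not depend on $\theta_j$. We now use the identity
\[ I\,d\theta+b\,dI=I\,d(\theta-b)+d(bI), \]
valid for any function $b$. Replacing $\theta_j$ by $\theta_j-\sigma_j$ only changes the origin of this angle, so we may assume that $\sigma_j=0$. Then we replace $\theta_i$ by $\theta_i-\eps^{i-j}\sigma_i$ for $i<j$. We obtain a skew map $\Psi$ over $\psi_j$ such that
\[ \Psi^*d\Theta_{j-1}=d\Theta_j+\eps^{1-j}d\sigma' . \]

\medskip\noindent\emph{Step 2: correction of the symplectic form.} We use Moser's path method \cite{Mos65}. For $0\leq t\leq1$, let
\[ \Omega_t=\eps^{j-1}d\Theta_j+t\,d\sigma'=\sum_{i\leq j}\eps^{j-i}dI_i\wedge d\theta_i+\sum_{l>j}\eps^{j-l}dp_l\wedge dq_l+t\,d\sigma', \]
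and let us solve $\iota_{X_t}\Omega_t=-\sigma'$. Denote by $X^f$ the components of $X_t$ along $(\theta_j,I_j)$, and by $X^s$ those along the $z_l$ with $l>j$. Every term of $d\sigma'$ contains some $dp_l$ or $dq_l$, and none involves $\theta'$. So the equation splits as follows.
\begin{itemize}
\item Its components along $d\theta_i$, $i<j$, say that $X_t$ preserves $I_i$.
\item Its components along $d\theta_j$ and $dI_j$ express $X^f$ as a bounded linear function of $X^s$.
\item Its components along $dp_l$ and $dq_l$ express $X^s$ as $O(\eps)$ plus a linear function of $(X^f,X^s)$ of norm $O(\eps)$.
\item Its components along $dI_i$, $i<j$, express the $\theta_i$-component of $X_t$ as $\eps^{i-j}$ times a bounded linear function of $X^s$.
\end{itemize}
For small $\eps$ there is thus a unique solution. It is real-analytic in $x$ and independent of $\theta'$, and it satisfies $X^f,X^s=O(\eps)$ on a fixed complex neighborhood of $\T\times C_j$. Its flow from $t=0$ to $t=1$ is a skew map over a map $\mathrm{Id}+O(\eps)$, and it pulls $\Omega_1$ back to $\Omega_0$. The composition of $\Psi$ with this flow is therefore symplectic. It transforms $N_{j-1}$ into $K_j(w_j)+f(x)$, with $f=O(\eps)$ on a fixed complex neighborhood.

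\medskip\noindent\emph{Step 3: averaging.} Multiply the Poisson bracket by $\eps^{1-j}$. For functions of $x$ it then has the form required in Lemma~\ref{lemav}, with $(\theta,I)=(\theta_j,I_j)$, $\gamma=1$ and $\{q_l,p_l\}=\eps^{l-j}$ for $l>j$. The actions $I_i$, $i<j$, are parameters. We apply the lemma with $N=K_j$ and $\eta=C\eps$. This gives a symplectic skew map over a map $\mathrm{Id}+O(\eps)$, which transforms $K_j+f$ into $N_j(w_j)+f_*$, with $N_j=K_j+O(\eps)$ and $f_*$ negligible.

\medskip
Let $\Phi_j$ be the composition of $\Phi_{j-1}$ with these three maps. Together they form a skew map over $\psi_j\circ\phi$, where $\phi=\mathrm{Id}+O(\eps)$ is injective. The old remainder $R_{j-1}$ stays negligible, which gives (a). Property (b) follows from~\eqref{Ij}. Finally, $\psi_j\circ\phi(\T\times U')$ contains a fixed neighborhood of $C_{j-1}$, which gives (c).
\end{proof}

\subsection{Proof of double exponential stability}

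\begin{proof}[Proof of Theorem~\ref{thB}]
Apply Proposition~\ref{propnf} with $j=d$. The function $h=N_d$ depends only on $I$ and tends to $K$ on a fixed complex neighborhood of $D$. By Lemma~\ref{lemstable}, it is $(\kappa,p)$-steep on a fixed neighborhood $U\subset U_d$ of $D$, with $\kappa$ and $p$ fixed. So Proposition~\ref{propdouble} applies to $h+R_d$, with $\lambda_j=\eps^{1-j}$, for all initial actions in a fixed neighborhood $U'$ of $D$ which is relatively compact in $U$. By (c), the images of these solutions under $\Phi_d$ include all the solutions that start in a fixed neighborhood of $C_0$. By (b), their adiabatic invariants vary by $O(\eps)$.
\end{proof}

\section{Application to magnetic traps}

We now put~\eqref{lorentz} in the form~\eqref{slowfast}, and we prove parts (ii) and (iii) of Theorem~\ref{thC}.

\subsection{Guiding center coordinates}\label{seccoord}

Fix a shell $S(\mu_0,J_0)$. The starting points of the nearby $\mu_0$-arcs form an annulus transverse to $B$. On it, use the coordinate $\cJ-J_0$ and a real-analytic angle $\beta$. Integrating the density of the flux in the first coordinate, we write the flux form as $d\alpha\wedge d\beta$, with $\alpha=0$ on the shell. Extend $\alpha$ and $\beta$ as constants along the field lines, and let $s$ be the arc length measured from the annulus. We obtain real-analytic coordinates $x=X(\alpha,\beta,s)$ near the shell. Since $B$ is divergence-free, its flux form is $d\alpha\wedge d\beta$ everywhere.

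For $(\mu,\alpha)$ near $(\mu_0,0)$, the $\mu$-arcs are intervals $s_-\leq s\leq s_+$. Under the substitution
\begin{equation}\label{subst}
s=\tfrac12(s_++s_-)+\tfrac12(s_+-s_-)\cos\vartheta,
\end{equation}
the weight $ds/\sqrt{1-2\mu|B|}$ becomes real-analytic in $(\vartheta,\mu,\alpha,\beta)$. Hence $\cJ(\mu,\alpha,\beta)$ is real-analytic, and $\partial_\alpha\cJ\neq0$. The nearby shells are graphs $\alpha=\cA(\mu,J,\beta)$, and
\begin{equation}\label{flux}
F(\mu,J)=\frac1{2\pi}\int_\T\cA(\mu,J,\beta)\,d\beta .
\end{equation}

\begin{proposition}\label{proptrap}
The estimate of Theorem~\ref{thA} holds for every non-degenerate trap.
\end{proposition}

\begin{proof}
By compactness, we may assume that $\Delta$ is a small disc around $(\mu_0,J_0)$. Write the velocity as a covector $v=v_\alpha d\alpha+v_\beta d\beta+v_sds$. Equation~\eqref{lorentz} is the Hamiltonian system of $|v|^2/2$ for the differential of
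\[ \Theta=v_\alpha\,d\alpha+(v_\beta+\eps^{-1}\alpha)\,d\beta+v_s\,ds . \]
Following Gardner \cite{Gar59}, set $\bar\alpha=\alpha+\eps v_\beta$ and $\bar\beta=\beta-\eps v_\alpha$. Up to an exact form,
\[ \Theta=\eps\big(v_\beta\,dv_\alpha+\eps^{-1}v_s\,ds+\eps^{-2}\bar\alpha\,d\bar\beta\big). \]
In the time $t/\eps$ we thus obtain~\eqref{slowfast}, with $z_1=(v_\beta,v_\alpha)$, $z_2=(v_s,s)$ and $z_3=(\bar\alpha,\bar\beta)$. The Hamiltonian $H_\eps$ is $|v|^2/2$, the metric being evaluated at $(\bar\alpha-\eps v_\beta,\bar\beta+\eps v_\alpha,s)$. It is analytic in $\eps$, so $H_\eps=H_0+O(\eps)$. Let us check Definition~\ref{defit}.

First, $H_0=(v_s^2+|v_\perp|^2)/2$, where $v_\perp$ is the part of $v$ orthogonal to the field. The covector $v_\perp$ lies in the plane spanned by $d\alpha$ and $d\beta$, and its two components differ from $(v_\alpha,v_\beta)$ by multiples of $v_s$. Since $|d\alpha\wedge d\beta|=|B|$, the curve $|v_\perp|=r$ is an ellipse of area $\pi r^2/|B|$ in the $z_1$-plane. So $I_1$ is the magnetic moment, $\theta_1$ is the suitably oriented polar angle of $v_\perp$, and
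\[ K_1=v_s^2/2+I_1|B| . \]
Next, for energies close to $1/2$, the motion of $K_1$ in the $z_2$-plane is periodic between two simple turning points. We take for $(I_2,\theta_2)$ its action-angle variables, the angle being measured from the first turning point. The resulting function $K_2$ equals $1/2$ exactly when $\cJ(I_1,\bar\alpha,\bar\beta)=I_2$.

Last, since $\partial_\alpha\cJ\neq0$, the level curves of $K_2$ in the $z_3$-cylinder are regular and closed. We take for $(I_3,\theta_3)$ their action-angle variables, the angle being measured from $\bar\beta=0$. By~\eqref{flux}, the level $K=1/2$ is the graph $D$ of $F$.

Since $\partial_{I_3}K\neq0$, the function $K-1/2$ is the product of $I_3-F$ and a non-vanishing function. A holomorphic germ that vanishes at the origin also vanishes on its critical set near the origin. So this critical set does not change when the germ is multiplied by a non-vanishing function. Applying this to restrictions to affine subspaces, we see that $K$ is of finite type on $D$.

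A particle launched on $S(\mu,J)$ has $z(0)$ within $O(\eps)$ of the torus $I=(\mu,J,F(\mu,J))$. By Theorem~\ref{thB}, $z(t)$ remains within $O(\eps)$ of this torus. The torus projects onto the shell, and $I_1=\mu$ on it. The factor $\eps$ in the change of time is absorbed by decreasing $c$.
\end{proof}

\subsection{Generic traps}

The subspaces of the tangent plane to the graph of $F$ correspond, by projection, to the subspaces $V\subset\R^2$. Hence a trap is non-degenerate if and only if the functions~\eqref{secondorder} built from $F$ have an isolated critical point at $0$, for all points of $\Delta$ and all non-zero $V\subset\R^2$.

\begin{proof}[Proof of Theorem~\ref{thC}(ii)]
In \S\ref{seccoord}, the function $F$ was obtained from $B$ by solving analytic differential equations, by the implicit function theorem, and by integrals over fixed compact sets, thanks to~\eqref{subst}. With the same transverse annulus, a field close to $B$ therefore has a flux function uniformly close to $F$ on a complex neighborhood. Openness follows from Lemma~\ref{lemstable}.

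For density, we choose polynomial vector fields $\xi_1,\dots,\xi_N$ on $\R^3$ and set $\varphi_\tau=\mathrm{Id}+\sum_i\tau_i\xi_i$. Let $B_\tau$ be the field whose flux form is the image under $\varphi_\tau$ of the flux form of $B$. It is real-analytic and divergence-free. Let $m=m(2)$ be given by Lemma~\ref{lemgen}. It is enough to choose the $\xi_i$ so that $\tau\mapsto T^mF_\tau(\mu,J)$ is a submersion at $\tau=0$ for all $(\mu,J)\in\Delta$. This condition is open with respect to $(\mu,J)$ and persists when more fields are added. By compactness, it suffices to obtain it at one arbitrary point $(\mu_0,J_0)$.

\medskip\noindent\emph{The first variation.} In the coordinates $X_\tau=\varphi_\tau\circ X$, the flux form of $B_\tau$ is still $d\alpha\wedge d\beta$. Moreover $dl=|\partial_sX_\tau|\,ds$ and $|B_\tau|=|\partial_sX_\tau|/|\det DX_\tau|$. In the direction of a field $\xi$, the variations of $\log dl$ and of $\log|B|$ are thus $e$ and $e-\dv\xi$, where $e=\partial_sX\cdot\partial_s\xi$. Therefore
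\begin{equation}\label{var}
\delta\cJ=\frac1\pi\int_{s_-}^{s_+}\Big(e\sqrt{1-2\mu|B|}+\frac{\mu|B|(\dv\xi-e)}{\sqrt{1-2\mu|B|}}\Big)ds,\qquad
\delta F=-\frac1{2\pi}\int_\T\frac{\delta\cJ}{\partial_\alpha\cJ}\Big|_{\alpha=\cA}d\beta .
\end{equation}
These formulas make sense for smooth $\xi$. By~\eqref{subst}, the $m$-jet of $\delta F$ at $(\mu_0,J_0)$ depends continuously on $\xi$ in the $C^{m+1}$ topology near the shell. Let $\mathcal V$ be the space of the jets obtained from polynomial fields. It has finite dimension, hence is closed, so it also contains the jets obtained from smooth fields. We will show that $\mathcal V$ contains all $m$-jets.

\medskip\noindent\emph{Test fields.} For $k\geq0$, take near the shell
\[ \xi=\frac{\alpha^{k+1}}{k+1}\,\chi(\beta,s)\,\partial_\alpha X, \]
where $\chi$ is smooth and supported near an interior point $(\beta_0,s_0)$ of the shell. Then $\dv\xi-\alpha^k\chi$ and $e$ are both equal to $\alpha^{k+1}$ times a combination of $\chi$ and $\partial_s\chi$ with smooth coefficients. After an integration by parts in $s$, formula~\eqref{var} becomes $\delta F=\iint\chi\,\mathcal K\,d\beta\,ds$, with a smooth kernel $\mathcal K(\mu,J,\beta,s)$. Letting $\chi$ tend to a Dirac mass, we find that the $m$-jet of $\mathcal K(\cdot,\cdot,\beta_0,s_0)$ belongs to $\mathcal V$.

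Set $y=\cA(\mu,J,\beta_0)$. Since $\partial_J\cA\neq0$, the pair $(\mu,y)$ is a system of coordinates near $(\mu_0,J_0)$, and $y=0$ at this point. With $b=|B|(0,\beta_0,s_0)$, we have
\[ \mathcal K(\mu,J,\beta_0,s_0)=-\frac{\mu}{2\pi^2\,\partial_\alpha\cJ(\mu,0,\beta_0)}\;\frac{b\,y^k}{\sqrt{1-2\mu b}}+O(y^{k+1}). \]
The first factor is non-zero and does not depend on $s_0$. As $s_0$ varies, $b$ takes infinitely many values. The derivative of order $i$ of $(1-2\mu b)^{-1/2}$ at $\mu_0$ is a non-zero constant times
\[ (1-2\mu_0b)^{-1/2}\Big(\frac{b}{1-2\mu_0b}\Big)^i . \]
By Vandermonde's determinant, the $m$-jets of these functions of $\mu$ span all the $m$-jets in one variable. A descending induction on $k$, from $m$ to $0$, now shows that $\mathcal V$ contains all the jets divisible by $y^k$. The case $k=0$ ends the proof.
\end{proof}

\subsection{The dipole}

\begin{proof}[Proof of Theorem~\ref{thC}(iii)]
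In terms of the latitude $\vartheta$, the field lines of the dipole are the curves $|x|=L\cos^2\vartheta$. Along them
\[ |B|=\frac{b(\vartheta)}{L^3},\qquad b(\vartheta)=\frac{\sqrt{1+3\sin^2\vartheta}}{\cos^6\vartheta},\qquad dl=L\cos\vartheta\,\sqrt{1+3\sin^2\vartheta}\;d\vartheta . \]
For $0<u<1$, define $\vartheta_u\in(0,\pi/2)$ by $u\,b(\vartheta_u)=1$, and set
\[ Y(u)=\frac2\pi\int_0^{\vartheta_u}\sqrt{1-ub(\vartheta)}\,\cos\vartheta\,\sqrt{1+3\sin^2\vartheta}\;d\vartheta . \]
This function is real-analytic, positive and decreasing, and it has a finite limit $Y(0)>0$ at $0$. Since $\cos^6\vartheta_u\geq u$,
\begin{equation}\label{cusp}
Y(0)-Y(u)\geq\frac2\pi(1-\sin\vartheta_u)\geq\frac1\pi\cos^2\vartheta_u\geq\frac1\pi u^{1/3}.
\end{equation}
We have $\cJ=L\,Y(2\mu L^{-3})$ and $\partial_L\cJ>0$. The shells are the surfaces $L=\mathrm{const}$, cut at the mirror points, and their flux function is $F=1/L$. So the graph of $F$ is given by
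\begin{equation}\label{dipolegraph}
JF=Y(2\mu F^3),
\end{equation}
and $\partial_JF\neq0$. We check the functions~\eqref{secondorder} according to the dimension of $V$.

\medskip\noindent\emph{Lines.} If the critical point is not isolated and $\dim V=1$, the graph contains a segment. On it $\mu$, $J$ and $F$ are affine functions of a parameter $t$. The polynomials $P=JF$ and $Q=2\mu F^3$ satisfy $P=Y(Q)$ on an interval. If $Q$ were constant, so would be $\mu$, $F$ and then $J$. Hence $Q$ is not constant, and $\{(Q(t),P(t)):t\in\C\}$ is an algebraic curve. This curve contains a piece of the graph of $Y$, and by analyticity all of it.

So for each $u\in(0,1)$ there is $t_u\in\C$ with $Q(t_u)=u$ and $P(t_u)=Y(u)$. Along a sequence $u\to0$, the points $t_u$ converge to a root $t_0$ of $Q$. We have $P(t_0)=Y(0)\neq0$, so the affine function $F$ does not vanish at $t_0$. Thus $t_0$ is a root of the affine function $\mu$, and a simple root of $Q$. It follows that $|Y(u)-Y(0)|=O(|t_u-t_0|)=O(u)$ along the sequence, which contradicts~\eqref{cusp}.

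\medskip\noindent\emph{The plane.} If the critical point is not isolated and $V=\R^2$, then $\nabla F$ is constant on a complex curve through a point of $\Delta$. On this curve $\det\nabla^2F=0$. This determinant does not vanish identically, since the graph would then be developable and would contain a segment. By~\eqref{dipolegraph}, $F$ is $J^{-1}$ times a function of $\mu/J^3$. Therefore $\det\nabla^2F$ is a power of $J$ times a function of $\mu/J^3$, and our curve is a level curve of $\mu/J^3$. But along such a curve $\partial_JF$ is a non-zero multiple of $J^{-2}$, which is not constant. This is a contradiction.
\end{proof}

\section{Application to the three-body problem}

This last section is devoted to Theorem~\ref{thD}. All the constants depend only on the masses and on $e_\pm$.

\subsection{The lunar regime}

Let $m_0,m_1$ be the masses of the inner pair and $m_2$ the outer mass. Set $M_1=m_0+m_1$, $M_2=M_1+m_2$, $\hat m_1=m_0m_1/M_1$ and $\hat m_2=M_1m_2/M_2$. In Jacobi coordinates (see \cite{Fej02}),
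\[ H=\sum_{j=1}^2\Big(\frac{|P_j|^2}{2\hat m_j}-\frac{\hat m_jM_j}{|Q_j|}\Big)-\hat m_1m_2\frac{|Q_1|^2}{|Q_2|^3}\,\frac{1+3\cos2\zeta}{4}+O\Big(\frac{|Q_1|^3}{|Q_2|^4}\Big), \]
where $\zeta$ is the angle between $Q_1$ and $Q_2$. We use the Delaunay variables $L_j=\hat m_j\sqrt{M_ja_j}$ and $G_j=\pm L_j\sqrt{1-e_j^2}$, which are conjugate to the mean anomalies $\ell_j$ and to the longitudes of the pericenters $g_j$. By scaling and reflection, we may assume that $a_1(0)=1$ and $G_2>0$. Set
\[ \delta=\varrho^{1/2},\qquad\hat L_2=\delta L_2,\qquad G=G_1,\qquad g=g_1-g_2,\qquad\Gamma=\delta(G_1+G_2). \]
The quantity $\Gamma$ is a first integral, which we treat as a parameter. The reduced system has actions $I=(L_1,\hat L_2,G)$, angles $(\ell_1,\ell_2,g)$ and symplectic form
\[ dL_1\wedge d\ell_1+\delta^{-1}d\hat L_2\wedge d\ell_2+dG\wedge dg . \]
We work in a ball of small fixed radius around $I(0)$. There $L_1$, $\hat L_2$, $|G|$ and $\Gamma$ are bounded and bounded away from zero, and the eccentricities stay away from $0$ and $1$. Hence
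\[ H=-\frac{\kappa_1}{2L_1^2}-\delta^2\frac{\kappa_2}{2\hat L_2^2}+\delta^6\mathcal P,\qquad\kappa_j=\hat m_j^3M_j^2, \]
where $\mathcal P$ is real-analytic and $O(1)$ on a complex neighborhood of fixed width.

The average of $|Q_1|^2$ over $\ell_1$ is $a_1^2(1+3e_1^2/2)$. The averages of $|Q_2|^{-3}$ and $|Q_2|^{-3}\cos2\zeta$ over $\ell_2$ are $a_2^{-3}(1-e_2^2)^{-3/2}$ and $0$. So the average of $\mathcal P$ over $(\ell_1,\ell_2)$ is $W+O(\delta^2)$, where
\[ W(I)=\kappa_3\,\frac{L_1^2\,(3G^2-5L_1^2)}{\hat L_2^3\,(\Gamma-\delta G)^3} \]
and $\kappa_3>0$ depends only on the masses. With $k=\kappa_3L_1^2(\hat L_2\Gamma)^{-3}$, we find
\begin{equation}\label{Wder}
\partial_GW=6kG+O(\delta),\qquad\partial_G^2W=6k+O(\delta),\qquad\partial_G^3W=54k\,\delta/\Gamma+O(\delta^2).
\end{equation}

\subsection{Normal form}

We set $\eps=\delta^3$ and apply Lemma~\ref{lemav} four times. Each time we extend the transformation to the angles already eliminated as a skew map~\eqref{skew}, so the earlier remainders stay negligible.
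\begin{enumerate}
\item Take $\theta=\ell_1$, let $N$ be the sum of the two Keplerian terms, and let $f=\delta^6\mathcal P$. We have $\gamma=1$ and $\{\ell_2,N\}=O(\delta^3)$, so $\eta=C\delta^3$. Up to a negligible term, $\mathcal P$ is replaced by its average over $\ell_1$ plus $O(\delta^3)$.
\item Now $L_1$ is a parameter. Drop the first Keplerian term, divide the Hamiltonian by $\delta^2$ and the bracket by $\delta$. Take $\theta=\ell_2$ and $N=-\kappa_2/(2\hat L_2^2)$. We have $\gamma=\delta^{-1}$ and $f=O(\delta^4)$, so again $\eta=C\delta^3$. Up to a negligible term, $\mathcal P$ is replaced by a function $W+O(\delta^2)$ of $I$ and $g$.
\item Now $\hat L_2$ is also a parameter. Drop the second Keplerian term and normalize the coefficient of $W$ to $1$. Take $\theta=g$ and $N=W$, which is allowed by~\eqref{Wder}. We have $\gamma=1$ and $\eta=C\delta^2$. We obtain a function $W+O(\delta^2)$ of $I$ alone, plus a term $O(e^{-c/\delta^2})$.
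\item Apply the lemma once more, with this function of $I$ as $N$, this last term as $f$, and $\eta=\delta^3$. The new remainder is negligible.
\end{enumerate}
Altogether we have a symplectic embedding that moves the actions by $O(\delta^2)$, whose image contains the initial condition, and which transforms $H$ into $h+R$. Here $R$ is negligible and
\begin{equation}\label{hthree}
h(I)=-\frac{\kappa_1}{2L_1^2}-\delta^2\frac{\kappa_2}{2\hat L_2^2}+\delta^6\big(W+O(\delta^2)\big)
\end{equation}
on a complex neighborhood of fixed width of a ball $U$ of fixed radius centered at $I(0)$.

\subsection{Steepness and conclusion}

The function $h$ is concave in $\hat L_2$ and convex in $G$, and the leading part of $W$ is quadratic in $G$. Steepness will come from the term of order $\delta$ in $\partial_G^3W$, which is just large enough to dominate the error in~\eqref{hthree}. We verify a quantitative form of Nekhoroshev's three-jet condition, which Pinzari \cite{Pin13} used in the planetary regime.

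\begin{lemma}\label{lemthree}
For small $\delta$, the function $h$ is $(\delta^8,3)$-steep on $U$.
\end{lemma}

\begin{proof}
The three components of $\nabla h$ have exact orders $1$, $\delta^2$ and $\delta^6$. So a vector $v$ orthogonal to $\nabla h(I)$ satisfies $v_1=O(\delta^2|v_2|+\delta^6|v_3|)$. Using $(v_2,v_3)$ as coordinates on this plane, we get from~\eqref{Wder} and~\eqref{hthree}
\begin{equation}\label{hess}
d^2h(v,v)=-\delta^2\big(3\kappa_2\hat L_2^{-4}+O(\delta^2)\big)v_2^2+O(\delta^6)\,v_2v_3+\delta^6\big(6k+O(\delta)\big)v_3^2 .
\end{equation}
The eigenvalues of this form have exact orders $\delta^2$ and $\delta^6$. For $\Lambda=\nabla h(I)^\perp$ and $u\in\Lambda$ with $|u|\leq\delta^8$, it follows that $|\Pi_\Lambda\nabla h(I+u)|\geq c\delta^6|u|$. So in this case one ball suffices.

Now let $\Lambda$ be spanned by a unit vector $v$. If $|d^2h(v,v)|\leq\delta^7$, then~\eqref{hess} gives $v_2=O(\delta^2)$. Hence $v_1=O(\delta^4)$ and $|v_3|\geq1/2$, and
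\[ d^3h(v,v,v)=\delta^6\,\partial_G^3W\,v_3^3+O(\delta^8)=54k\,\Gamma^{-1}\delta^7v_3^3+O(\delta^8). \]
In all cases, the function $q(u)=v\cdot\nabla h(I+uv)$ therefore satisfies $|q'(0)|+|q''(0)|\geq c\delta^7$. Its derivatives are bounded. So on $|u|\leq\delta^8$, one of $|q'|$ and $|q''|$ is everywhere at least $c\delta^7/4$.

If it is $|q'|$, the set $\{|q|\leq\delta^8\xi^3\}$ is an interval of length at most $\xi$. If it is $|q''|$, then outside an interval of length at most $\xi$ we have $|q'|\geq c\delta^7\xi/8$. On each side of this interval $q$ is monotone, and $\{|q|\leq\delta^8\xi^3\}$ is an interval of length at most $\xi$. So three intervals suffice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thD}]
By Lemma~\ref{lemthree}, Proposition~\ref{propdouble} applies to $h+R$, with $\eps=\delta^3=\varrho^{3/2}$. Going back to the Delaunay variables, we find that $L_1$, $\hat L_2$ and $G$ vary by $O(\delta^2)=O(\varrho)$ for $|t|\leq\exp(\exp(c\varrho^{-3/2}))$. Since $\delta G_2=\Gamma-\delta G$, the quantities $a_j/a_j(0)$ and $e_j$ are Lipschitz functions of these three actions. They also vary by $O(\varrho)$, which in particular excludes collisions. Undoing the normalization $a_1(0)=1$ multiplies the time by $a_1(0)^{3/2}$.
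\end{proof}

\appendix
\section{Proof of the averaging lemma}\label{app}

We prove Lemma~\ref{lemav} by the iteration of \cite{Nei84}. Consider a Hamiltonian $N+Z+f$, where $Z$ does not depend on $\theta$, and set
\[ \chi=\frac1{2\pi\,\partial_IN}\int_0^{2\pi}t\,(f-[f])(\theta+t,I,y)\,dt . \]
Then $\partial_IN\,\partial_\theta\chi=f-[f]$, and $\sup|\chi|\leq C\sup|f|$ on any $V_r$. Let $X^t$ be the flow of $\chi$, and let $f_t=tf+(1-t)[f]$. Differentiating $(N+Z+f_t)\circ X^t$ with respect to $t$, we obtain
\begin{equation}\label{step}
(N+Z+f)\circ X^1=N+Z+[f]+f^+,\qquad f^+=\int_0^1\big(\{N,\chi\}_y+\{Z+f_t,\chi\}\big)\circ X^t\,dt .
\end{equation}

We first apply this with $Z=0$. By Cauchy's estimates, the vector field of $\chi$ is $O(\gamma\nu)=O(\eta)$ on $V_{3\rho}$. So $X^t$ maps $V_{2\rho}$ into $V_{3\rho}$, and the new perturbation $f_1$ satisfies $|f_1|\leq C_1\eta\nu$ on $V_{2\rho}$.

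Next, fix an integer $m\geq1$ and set $\rho_k=2\rho-(k-1)\rho/m$. Assume that for some $k\leq m$ we have reached a Hamiltonian $N+[f]+g_k+f_k$ on $V_{\rho_k}$, where
\[ g_k=\sum_{1\leq i<k}[f_i],\qquad|f_i|\leq2^{1-i}C_1\eta\nu\quad\text{on }V_{\rho_i},\quad i\leq k . \]
Apply~\eqref{step} with $Z=[f]+g_k$, and with $f_k$ in place of $f$. On the domain of width $\rho_k-\rho/2m$, the corresponding function $\chi_k$ satisfies $|\nabla\chi_k|\leq Cm\sup|f_k|$. Its vector field is therefore at most $C2^{-k}m\eta^2$. If $m\eta$ is small enough, this is less than $\rho/2m$, and the flow is defined on $V_{\rho_{k+1}}$ up to time one.

On the same domain we have $|\{y_l,N\}|\leq\eta$ and $\gamma|\nabla[f]|\leq C\eta$, the latter because $[f]$ is bounded by $\nu$ on $V_{4\rho}$. Since $g_k$ and $f_k$ are $O(\eta\nu)$, their gradients multiplied by $\gamma$ are at most $Cm\eta^2$. Hence
\[ \sup_{V_{\rho_{k+1}}}|f_{k+1}|\leq C(m\eta+m^2\eta^2)\sup_{V_{\rho_k}}|f_k| . \]
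Choose $m=\lfloor c_0/\eta\rfloor$, with $c_0$ so small that the factor on the right is at most $1/2$. The induction then runs up to $k=m+1$, and $\rho_{m+1}=\rho$. We set $g=g_{m+1}$ and $f_*=f_{m+1}$, so that $|g|\leq2C_1\eta\nu$ and $|f_*|\leq2^{-m}C_1\eta\nu$. Finally, the sum of the $\sup|\nabla\chi_k|$, including the first step, is at most $C\nu+Cm\eta\nu\leq C\nu$. Multiplying by $\gamma$ gives $|\phi-\mathrm{Id}|\leq C\eta$. \qed

\end{document}
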